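\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\cX{\mathcal{X}}
\def\Re{\operatorname{Re}}

\title[Symplectic forms on elliptic surfaces]
{Symplectic forms on elliptic surfaces:\\ Periods and Lagrangian spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a symplectic Torelli theorem for simply connected complex surfaces
of Kodaira dimension one. Within a deformation class, a K\"ahler form (or
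any symplectic form taming the complex structure) is determined up to
symplectomorphism by its periods. We also determine the homology classes of
Lagrangian spheres. On a minimal surface they are exactly the classes of
square $-2$ orthogonal to the canonical class and to the symplectic class.
No genericity or largeness assumption is made on the symplectic class.
\end{abstract}

\maketitle

\section{Introduction}

A symplectic form $\omega$ on a closed four-manifold has two basic
cohomological invariants, its class $[\omega]$ and its canonical class $K$.
How much of the symplectic topology they control is known in only a few
cases (see the survey \cite{Sa}). Two K\"ahler forms in the same class for
the same complex structure are isotopic, by convexity. This argument fails
when the complex structure varies, because a fixed class need not remain
K\"ahler, or even of type $(1,1)$.

A related problem concerns Lagrangian spheres. The class $A$ of such a
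sphere satisfies
\begin{equation}\label{eq:nec}
A^2=-2,\qquad K\cdot A=0,\qquad [\omega]\cdot A=0,
\end{equation}
where, as throughout, we identify homology and cohomology by Poincar\'e
duality. One is thus led to ask:

\begin{question}\label{q:main}
Fix a deformation class of K\"ahler surfaces. Is a K\"ahler form determined
up to symplectomorphism by its periods? Which solutions of
\eqref{eq:nec} are represented by Lagrangian spheres?
\end{question}

On rational and ruled surfaces, cohomologous symplectic forms are
diffeomorphic \cite{LM,LL}, and Li and Wu \cite{LW} have determined the
classes of Lagrangian spheres and the action of symplectomorphisms on
homology. These results rest on the abundance of pseudo-holomorphic curves
when $b^+=1$. For K3 surfaces, both parts of the question can be answered
with the Torelli theorem and the surjectivity of the period map (see
\cite{BHPV,AV}).

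For properly elliptic surfaces neither tool is available in general. The
action of monodromy and of diffeomorphisms on homology was studied by
Friedman and Morgan \cite{FM} and by L\"onne \cite{Lo}, and the set of
symplectic classes by Hamilton \cite{Ha} and by Dorfmeister and Li
\cite{DL}. By a theorem of Gompf \cite{Go}, a Lefschetz fibration determines
its symplectic form up to deformation. However, this comparison of two
forms involves adding a large multiple of the fiber class, and so does the
usual construction of a Lagrangian sphere from two Hamiltonian isotopic
vanishing cycles. As far as we know, Question \ref{q:main} has remained
open for these surfaces.

In this paper we answer it for all simply connected surfaces of Kodaira
dimension one. A minimal such surface $X$ is an elliptic fibration over
$\PP^1$ with at most two multiple fibers, of coprime multiplicities
$p,q\ge1$. Setting $n=\chi(\cO_X)=p_g+1$, we call $(n,p,q)$ the {\it type}
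of $X$. The fiber class is $F=pqf$ with $f$ primitive, and
$K_X=(npq-p-q)f$ is a positive multiple of $f$ (see \cite{FM}).

A {\it taming form} on $X$ is a closed $2$-form $\omega$ such that
$\omega(v,iv)>0$ for every tangent vector $v\ne0$. Such a form is
symplectic, and K\"ahler forms are examples. The {\it homology
orientation} of $X$ is the orientation of the maximal positive subspaces of
$H^2(X,\R)$ given by a K\"ahler class and the complex orientation of
$H^{2,0}$.

\begin{theo}\label{th:torelli}
Let $X,X'$ be minimal simply connected surfaces of Kodaira dimension one
and of the same type, with taming forms $\omega,\omega'$. An isometry
$\phi:H^2(X',\Z)\to H^2(X,\Z)$ is induced by a symplectomorphism
$(X,\omega)\to(X',\omega')$ if and only if $\phi(K_{X'})=K_X$,
$\phi([\omega'])=[\omega]$, and $\phi$ preserves the homology orientation.
\end{theo}

\begin{theo}\label{th:spheres}
For $(X,\omega)$ as above, a class $A\in H_2(X,\Z)$ is represented by an
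embedded Lagrangian sphere if and only if it satisfies \eqref{eq:nec}.
\end{theo}

Write $H=H^2(X,\Z)$, and let $O^+(H,f)$ be the group of isometries which
fix $f$ and preserve the homology orientation. By Theorem \ref{th:torelli},
the image of $\mathrm{Symp}(X,\omega)$ in $O(H)$ is the stabilizer of
$[\omega]$ in $O^+(H,f)$. When $b^+>1$ we can say more.

\begin{cor}\label{cor:periods}
Assume that $n\ge2$. Taking periods gives a bijection from the set of
symplectomorphism classes of taming forms on surfaces of type $(n,p,q)$ to
$$\{a\in H\otimes\R\ |\ a^2>0,\ a\cdot f>0\}\,/\,O^+(H,f).$$
If $[\omega]$ is rational, for instance if it is an ample class, then
infinitely many homology classes contain Lagrangian spheres.
\end{cor}

Blowing up introduces only the expected new spheres.

\begin{theo}\label{th:blowup}
Let $X$ be obtained by $k$ blowups from a minimal surface as above, with
exceptional classes $E_1,\dots,E_k$, and let $\omega$ be a taming form on
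$X$.

$(i)$ Theorem \ref{th:torelli} holds for such surfaces, with the added
condition that $\phi$ maps the set $\{E'_i\}$ to the set $\{E_i\}$.

$(ii)$ A class $A$ is represented by a Lagrangian sphere if and only if it
satisfies \eqref{eq:nec} and either is orthogonal to all the $E_i$ or is of
the form $E_i-E_j$.
\end{theo}

\begin{remark}
When $p_g>0$, the mechanism is the following. Regluing an elliptic
fibration by translations in the fibers changes the periods of the
holomorphic $2$-forms by arbitrary multiples of $F$. Any class $a$ with
$a\cdot F\ne0$ can therefore be kept of type $(1,1)$ while the surface
varies. This is not enough, since for rational $a$ the resulting surfaces
are projective and may contain curves on which $a$ is negative. If we only
ask for a taming form in the class $a$, then the regluing parameter can
move in a ball, in which only countably many points are bad.

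The regluing goes back to Kodaira \cite{Ko}. Our description of it by
differential forms is modeled on Verbitsky's degenerate twistor
deformations \cite{Ve}, whose taming forms were studied in the
hyperk\"ahler setting in \cite{SV}. Perturbing to a complex structure with
few curves has been used for packing problems in \cite{LMS,EV}. When
$p_g=0$ there is no regluing parameter, and we use the inflation results of
\cite{Mc,LL,LW} instead.
\end{remark}

\begin{remark}
We say nothing about symplectic forms which tame no complex structure.
Also, Theorem \ref{th:torelli} classifies forms up to diffeomorphism, not
up to isotopy. The two classifications can differ in dimension four
\cite{T4}.
\end{remark}

Section \ref{s:twists} shows that cohomologous taming forms are isotopic
along suitable families of elliptic surfaces. In \S\ref{s:families} we
prove that families with irreducible fibers connect all generic surfaces
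of a given type and have monodromy group $O^+(H,f)$. Lagrangian spheres are
constructed in \S\ref{s:nodal}, and the theorems are deduced in
\S\ref{s:proofs}.

\section{Taming forms and twists of elliptic fibrations}\label{s:twists}

In this section $X$ is a simply connected compact complex surface with an
elliptic fibration $\pi:X\to\PP^1$, not necessarily minimal, with fiber
class $F$. Since $b_1(X)$ is even, $X$ is K\"ahler \cite{BHPV}. Two
symplectic forms are {\it isotopic} if they are joined by a path of
cohomologous symplectic forms. By Moser's theorem they then differ by a
diffeomorphism isotopic to the identity.

\subsection{Classes of taming forms}

Give $H^0(K_X)$ the norm $\|\Omega\|^2=\int\Omega\wedge\bar\Omega$. For
$a\in H^2(X,\R)$, let $P(a)\in H^0(K_X)^*$ be the linear form
$\Omega\mapsto a\cdot[\Omega]$. Write $a=a^{1,1}+[\theta+\bar\theta]$ with
$\theta$ a holomorphic $2$-form. Then $\|P(a)\|=\|\theta\|$, so
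\begin{equation}\label{eq:square}
(a^{1,1})^2=a^2-2\|P(a)\|^2 .
\end{equation}

\begin{defi}
A class $a\in H^2(X,\R)$ is {\it admissible} if $a^2>0$ and $a\cdot C>0$
for every irreducible component $C$ of every fiber of $\pi$.
\end{defi}

The next lemma is a form of the comparison between the taming and K\"ahler
cones in \cite{LZ}.

\begin{lemma}\label{l:tame}
If $a$ contains a taming form, then $a$ is admissible and
$2\|P(a)\|^2<a^2$. Conversely, suppose that these two conditions hold and
that every irreducible curve in $X$ lies in a fiber. Then $a$ contains a
taming form $\kappa+\Re\Omega$, with $\kappa$ K\"ahler and $\Omega$
holomorphic.
\end{lemma}

\begin{proof}
Adding the real part of a $(2,0)$-form to $\omega$ does not change
$\omega(v,iv)$. If $\omega\in a$ is taming, then so is
$\omega-\theta-\bar\theta$. Its class $a^{1,1}$ therefore has positive
square, and the first statement follows from \eqref{eq:square}.

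For the converse we use the theorem of Buchdahl and Lamari \cite{Bu,La}: on
a compact K\"ahler surface, a real $(1,1)$-class is K\"ahler if it has
positive square, is positive on every irreducible curve, and has positive
product with some K\"ahler class. The class $a^{1,1}$ has the first two
properties by assumption. It has the third by the Hodge index theorem,
because $F^2=0$ and both $a^{1,1}$ and any K\"ahler class are positive on
$F$. Take a K\"ahler form $\kappa\in a^{1,1}$ and $\Omega=2\theta$.
\end{proof}

\subsection{Twists}

Over the set of regular values of $\pi$, the holomorphic vector fields on
the fibers form a holomorphic line bundle. Let $\cE$ be the vector space of
compactly supported smooth $(0,1)$-forms with values in this bundle. Over a
small disc with coordinate $z$, the surface is the quotient of
$\{(z,w)\,|\,w\in\C\}$ by a holomorphic family of lattices, and an element
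$\eta\in\cE$ has the form $h(z)\,d\bar z\otimes\partial_w$.

The {\it twist} $X_\eta$ is the smooth manifold $X$ with the complex
structure whose $(1,0)$-forms are spanned in such a chart by
$$dz\qquad\text{and}\qquad dw+h\,d\bar z ,$$
and which is unchanged away from the support of $\eta$. This does not
depend on the chart. The structure is integrable: if
$h=\partial k/\partial\bar z$ locally, then $z$ and $w+k(z)$ are
holomorphic coordinates. The map $\pi$ is an elliptic fibration on $X_\eta$
with the same fibers as before. In particular $X$ and $X_\eta$ have the
same admissible classes.

\begin{lemma}\label{l:periods}
There are isometries $H^0(K_X)\cong H^0(K_{X_\eta})$ and a linear map
$\eta\mapsto\ell_\eta$ from $\cE$ to $H^0(K_X)^*$ such that the periods of
$X_\eta$ are
$$P_\eta(a)=P(a)+(a\cdot F)\,\ell_\eta .$$
This map is onto, even when restricted to the forms supported in a given
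disc of regular values.
\end{lemma}

\begin{proof}
A holomorphic $2$-form on $X$ is locally $\Omega=g(z)\,dz\wedge dw$. The
expressions $gh\,dz\wedge d\bar z$ define a $2$-form
$\langle\Omega,\eta\rangle$ on $\PP^1$, and we let $\ell_\eta(\Omega)$ be
its integral. The form
$$\Omega_\eta=\Omega+\pi^*\langle\Omega,\eta\rangle
=g\,dz\wedge(dw+h\,d\bar z)$$
is closed and of type $(2,0)$ on $X_\eta$, hence holomorphic. Its class is
$[\Omega]+\ell_\eta(\Omega)F$. As $F^2=0$ and $[\Omega]\cdot F=0$, the map
$\Omega\mapsto\Omega_\eta$ preserves norms. It is bijective because
$b^+=2p_g+1$ for both surfaces. Finally, if $\ell_\eta(\Omega)=0$ for all
$\eta$ supported in a disc, then $g$ vanishes on that disc and $\Omega=0$.
\end{proof}

\begin{prop}\label{p:twists}
Assume that $p_g>0$, and let $a$ be admissible.

$(i)$ For some $\eta$ supported in any prescribed disc of regular values,
$a$ contains a taming form $\kappa+\Re\Omega$ on $X_\eta$, with $\kappa$
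K\"ahler and $\Omega$ holomorphic.

$(ii)$ Any two forms in the class $a$ which tame twists of $X$ are
isotopic.
\end{prop}

\begin{proof}
Consider the following subsets of $H^0(K_X)^*$:
$$B=\{\ell\ |\ 2\|P(a)+(a\cdot F)\ell\|^2<a^2\},\qquad
Z=\Bigl\{-\frac{P(c)}{c\cdot F}\ \Big|\ c\in H^2(X,\Z),\ c\cdot F\ne0\Bigr\}.$$
The set $B$ is a non-empty open ball of real dimension $2p_g\ge2$, and $Z$
is countable. Hence $B\setminus Z$ is connected and dense in $B$.

An irreducible curve in $X_\eta$ which is not in a fiber has a class $c$
with $c\cdot F>0$ and $P_\eta(c)=0$, which forces $\ell_\eta\in Z$. Let
$\cE_a$ be the set of $\eta$ for which $a$ contains a form taming $X_\eta$.
Lemmas \ref{l:tame} and \ref{l:periods} give $(i)$, and also the inclusions
$$\{\eta\ |\ \ell_\eta\in B\setminus Z\}\ \subset\ \cE_a\ \subset\
\{\eta\ |\ \ell_\eta\in B\}.$$

Given $\eta_0,\eta_1\in\cE_a$, choose a finite dimensional subspace
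$V\subset\cE$ which contains them and maps onto $H^0(K_X)^*$. Inside $V$,
the set on the left is connected and is dense in the set on the right.
Therefore $\cE_a\cap V$ is connected. For $\eta\in\cE_a\cap V$, the forms
in $a$ which tame $X_\eta$ make up a convex set, so they lie in a single
isotopy class. Since taming is an open condition, this class is a locally
constant function of $\eta$. It is thus constant, which proves $(ii)$.
\end{proof}

\subsection{Families}

A {\it family} is a proper holomorphic submersion $\cX\to T$ together with
a holomorphic map $\cX\to\PP^1$ which restricts to an elliptic fibration on
each member $X_t$. A {\it chain} from $X$ to $X'$ is a finite sequence of
paths in the bases of families, with isomorphisms identifying the first
surface with $X$, the last with $X'$, and the end of each path with the
beginning of the next. Trivializing the families along these paths, we
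obtain a diffeomorphism $X\to X'$, well defined up to isotopy.

\begin{prop}\label{p:chain}
Let $\Phi:X\to X'$ be given by a chain, and let $\omega,\omega'$ be taming
forms on $X,X'$. Then $\omega$ and $\Phi^*\omega'$ are deformation
equivalent. If they have the same class $a$, and $a$ is admissible on every
surface along the chain, then they are isotopic.
\end{prop}

\begin{proof}
View the chain as a path of complex structures $X_t$ on a fixed manifold.
The taming forms on $X_t$ make up a non-empty convex set, and each of them
also tames the nearby structures. This proves the first statement. If
$p_g=0$, then $b^+=1$, and in that case cohomologous deformation equivalent
forms are isotopic by a theorem of McDuff and Li--Liu \cite{Mc,LL}.

If $p_g>0$, Proposition \ref{p:twists} attaches to each $t$ an isotopy
class of forms in $a$, namely the class of those which tame a twist of
$X_t$. It suffices to see that this class is locally constant in $t$. Take
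a form in $a$ which tames $(X_{t_0})_\eta$, with $\eta$ supported in a small
disc of regular values. For $t$ near $t_0$ this disc still consists of
regular values, and $\partial_w$ extends continuously in $t$. So $\eta$
extends to a continuous family $\eta_t$, and the same form tames
$(X_t)_{\eta_t}$.
\end{proof}

\section{Elliptic surfaces with irreducible fibers}\label{s:families}

Fix a type $(n,p,q)$. On a minimal surface whose fibers are all
irreducible, possibly multiple, every class with $a^2>0$ and $a\cdot f>0$
is admissible. We call a chain {\it irreducible} if all the surfaces along
it have irreducible fibers. We call a minimal surface {\it generic} if each
of its singular fibers is a reduced nodal rational curve or a multiple of a
smooth curve. By Moishezon \cite[Part II, \S1]{Mo}, every minimal surface
of our type has arbitrarily small deformations which are generic.

\begin{prop}\label{p:monodromy}
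Let $X,X'$ be generic surfaces of type $(n,p,q)$. Every isometry
$H^2(X',\Z)\to H^2(X,\Z)$ which preserves $f$ and the homology orientation
is induced by an irreducible chain.
\end{prop}

Without the condition on the fibers, and for $p_g>0$, this follows from the
deformation classification \cite{FM} and L\"onne's theorem \cite{Lo}. That
condition is essential for us, so we give a proof.

\subsection{Logarithmic transforms of Weierstrass models}\label{ss:log}

The minimal elliptic surfaces over $\PP^1$ with a section, with
$\chi(\cO)=n$ and with irreducible fibers are the smooth Weierstrass models
$$J:\quad y^2=x^3+g_2(z)\,x+g_3(z),\qquad \deg g_2\le4n,\quad\deg g_3\le6n.$$
They are parametrized by a Zariski open subset of a vector space. A general
$J$ has $12n$ nodal fibers. For a suitable system of vanishing paths, its
vanishing cycles are $u,v,u,v,\dots,u,v$, where $u,v$ is a basis of the
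homology of the fiber \cite[Part II]{Mo}. In particular its monodromy group
is $SL_2(\Z)$.

Let $b\in\C$ be a regular value, let $\gamma\in H_1(J_b,\Z)$ be primitive,
and let $m\ge1$. Near $b$, use the coordinates $(z,w)$ of
\S\ref{s:twists} with the zero section at $w=0$, and view $\gamma$ as a
lattice vector $\gamma(z)$. The {\it logarithmic transform} is defined by
making the base change $z=b+\sigma^m$, dividing by the free action
$(\sigma,w)\mapsto(e^{2\pi i/m}\sigma,\,w+\gamma(z)/m)$, and gluing the
quotient to $J\setminus J_b$ by
\begin{equation}\label{eq:log}
(\sigma,w)\longmapsto
\Bigl(b+\sigma^m,\ w-\frac{\gamma(z)}{2\pi i}\log\sigma\Bigr).
\end{equation}
The new fiber is $m$ times the curve $J_b/\langle\gamma/m\rangle$. We allow
$m=1$.

Let $\cP$ be the manifold of data $(J,b_1,\gamma_1,b_2,\gamma_2)$ with
$b_1\ne b_2$. Logarithmic transforms of multiplicities $p$ and $q$ give a
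family over $\cP$ of surfaces of type $(n,p,q)$ with irreducible fibers.
The manifold $\cP$ is connected. Indeed, it covers the connected manifold
of triples $(J,b_1,b_2)$, and for general $J$ we can turn $\gamma_i$ into
any primitive class by moving $b_i$ along a loop.

\begin{lemma}\label{l:connected}
Every generic surface $X$ is joined to a member of $\cP$ by an irreducible
chain.
\end{lemma}

\begin{proof}
We use Kodaira's classification of elliptic surfaces with a given Jacobian
(see \cite[Ch.~I, \S\S5--6]{FM}). The Jacobian of $X$ is a smooth
Weierstrass model $J$. Let $\mathcal J$ be its sheaf of holomorphic
sections. After a change of coordinate on $\PP^1$, the surface $X$ is
obtained from a member of $\cP$ with Jacobian $J$ by regluing along a class
in $H^1(\PP^1,\mathcal J)$. The exponential map
$H^1(\PP^1,R^1\pi_*\cO_J)\to H^1(\PP^1,\mathcal J)$ is onto, because
$H^2(\PP^1,R^1\pi_*\Z)\cong H^3(J,\Z)=0$. Represent the class by $\exp(c)$
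for a \v Cech cocycle $c$. Regluing along $\exp(tc)$, $t\in\C$, gives the
required family.
\end{proof}

For $X$ in $\cP$, let $G$ be the group of isometries of $H=H^2(X,\Z)$
induced by irreducible chains from $X$ to itself. Chains preserve $f$ and
the homology orientation, so $G\subset O^+(H,f)$. By Lemma
\ref{l:connected} and the connectedness of $\cP$, Proposition
\ref{p:monodromy} amounts to the equality $G=O^+(H,f)$, which may be
checked at any point of $\cP$.

\subsection{The Milnor lattice}\label{ss:milnor}

For small general $\alpha,\beta$, the function
$x^3+\alpha x+z^{6n-1}+\beta z-y^2$ is a Morsification of the singularity
$x^3+z^{6n-1}-y^2$, with $12n-4$ distinct critical values near $0$. Its
level sets compactify to Weierstrass models
\begin{equation}\label{eq:Js}
J_s:\quad y^2=x^3+\alpha x+z^{6n-1}+\beta z-s .
\end{equation}
These are smooth over $z=\infty$, where $g_3$ has a simple zero. So $J_s$
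is smooth unless $s$ is a critical value, in which case it has exactly one
node. For $s$ in a small disc, perform the logarithmic transforms at
$b_1=1$ and $b_2=2$, and call the result $X_s$.

A smooth $X_s$ contains the Milnor fiber of the singularity. The Milnor
lattice $\Lambda$ is even of rank $12n-4$. It is unimodular, since the link
$\Sigma(2,3,6n-1)$ is a homology sphere. The Milnor fiber misses a fiber of
$\pi$, and $H$ has rank $12n-2$. Hence
$$H=\Lambda\oplus\Lambda^\perp,\qquad f\in\Lambda^\perp,\qquad
f^\perp=\Lambda\oplus\Z f.$$
By a {\it root} we mean a vector of square $-2$. The monodromy group of the
singularity is the group $O^+(\Lambda)$ of isometries which preserve the
orientation of the maximal positive subspaces. The roots of $\Lambda$ form
one orbit under this group, and they span $\Lambda$. For $n=1$ these are
standard properties of $E_8$, and for $n\ge2$ they follow from Ebeling's
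theorem \cite{Eb}. By the Picard--Lefschetz formula, loops in the $s$-disc
show that
\begin{equation}\label{eq:levi}
O^+(\Lambda)\subset G,
\end{equation}
where $O^+(\Lambda)$ acts trivially on $\Lambda^\perp$.

For $\lambda\in\Lambda$, consider the Eichler transvection
$$T_\lambda(c)=c+(c\cdot f)\lambda-(c\cdot\lambda)f
-\tfrac12\lambda^2(c\cdot f)f .$$
An isometry which fixes $f$ and acts trivially on $f^\perp/\Z f$ agrees on
$f^\perp$ with a unique $T_\lambda$. It then equals $T_\lambda$, because an
isometry of the rank two lattice $\Lambda^\perp$ which fixes the isotropic
vector $f$ is the identity. Thus
$$O^+(H,f)=\Lambda\rtimes O^+(\Lambda).$$
We record one consequence. A root of $f^\perp$ has the form $\delta+jf$
with $\delta$ a root of $\Lambda$, and it is sent to $\delta$ by any
$T_\lambda$ with $\lambda\cdot\delta=j$. Therefore:

\begin{lemma}\label{l:roots}
The group $O^+(H,f)$ acts transitively on the roots of $f^\perp$.
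\end{lemma}

\subsection{Moving the multiple fibers}

\begin{proof}[Proof of Proposition \ref{p:monodromy}]
By \eqref{eq:levi}, we have $G=\Lambda'\rtimes O^+(\Lambda)$ for an
invariant subgroup $\Lambda'\subset\Lambda$. Let $d\ge0$ generate the ideal
of products $\Lambda'\cdot\Lambda$. Unimodularity gives
$\Lambda'\subset d\Lambda$. Applying the reflection in a root $\delta$ to
$\lambda\in\Lambda'$, we find that $(\lambda\cdot\delta)\delta\in\Lambda'$.
The roots form one orbit and span $\Lambda$, so it follows that
$\Lambda'=d\Lambda$. Consequently the projection
$$\epsilon:f^\perp=\Lambda\oplus\Z f\longrightarrow\Z/d,\qquad
\epsilon(f)=1,$$
is $G$-invariant, and it can be transported to every member of $\cP$. We
must show that $d=1$.

Take a general Weierstrass model $J$. The braid relation changes the
sequence of vanishing cycles $u,v,u,v,\dots$ into $u,u,v,u,\dots$ So there
is an embedded arc $I\subset\C$ joining two critical values, over which the
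two thimbles glue to a $2$-cycle $S$, and such that the monodromy of $J$
over $\C\setminus I$ is still $SL_2(\Z)$. Over a small disc $D$ around an
interior point of $I$, trivialize $J$ as $D\times\R^2/\Z^2$ using its
periods. We may assume that $S$ equals $(I\cap D)\times u$ there, with $u$
a linear circle.

Choose $b_2$ outside $I\cup D$, choose $b_1\in D\setminus I$, and choose
$\gamma_1$ with $u\cdot\gamma_1=1$. The transformed surface is identified
with $J$ away from the fibers over $b_1$ and $b_2$. So $S$ defines a class
$[S]\in f^\perp$ whenever $b_1\notin I$.

Move $b_1$ across $I$ inside $D$. To transport $[S]$, we push the arc ahead
of $b_1$, together with the cylinder over it. At the end, the transported
class is $[S]\pm[R]$, where $R$ is the product of a small circle around
$b_1$ with $u$. By \eqref{eq:log}, retracting $R$ to the reduced fiber
$J_{b_1}/\langle\gamma_1/p\rangle$ sends its two circle factors to
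$\gamma_1/p$ and $u$. These form a basis of the lattice of that curve, so
$[R]=\pm F/p=\pm qf$.

Now bring $b_1$ back to its initial position without meeting $I$. Since the
monodromy over $\C\setminus I$ is $SL_2(\Z)$, we can choose the path so that
$\gamma_1$ also returns to its initial value. The cycle $S$ stays fixed
during this second motion. We have found a loop in $\cP$ whose monodromy
sends $[S]$ to $[S]\pm qf$, and the invariance of $\epsilon$ gives
$d\mid q$. Exchanging the roles of $b_1$ and $b_2$ gives $d\mid p$. Hence
$d=1$.
\end{proof}

\section{Vanishing cycles for taming forms}\label{s:nodal}

Let $X_s$, $|s|\ll1$, be simply connected elliptic surfaces over $\PP^1$,
not necessarily minimal, which form a family except that $X_0$ has one
node. More precisely, we assume that the total space is smooth, and that
near the node it has coordinates $\xi\in\C^3$ in which
$s=\xi_1^2+\xi_2^2+\xi_3^2$. We take $s$ real and positive, and write
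$\delta\in H_2(X_s,\Z)$ for the vanishing class.

Let $\tilde X$ be the minimal resolution of $X_0$, with exceptional curve
$C$. It is an elliptic surface diffeomorphic to $X_s$. Both $\tilde X$ and
$X_s$ are obtained by attaching a disc bundle over $S^2$ to the complement
$X^\circ$ of a neighborhood of the node, whose boundary is $\R\PP^3$.
Restriction to $X^\circ$ therefore gives an isometry
\begin{equation}\label{eq:ident}
H^2(\tilde X,\R)\supset C^\perp\ \cong\ H^2(X^\circ,\R)\ \cong\
\delta^\perp\subset H^2(X_s,\R),
\end{equation}
which preserves the fiber class.

\begin{prop}\label{p:vanishing}
Let $\eta$ be supported in a small disc of regular values of $\tilde X$.
Let $\kappa$ be a K\"ahler form and $\Omega$ a holomorphic $2$-form on
$\tilde X_\eta$. Let $a\in\delta^\perp$ correspond to the orthogonal
projection of $[\kappa+\Re\Omega]$ to $C^\perp$. Then, for small $s>0$,
some twist of $X_s$ has a taming form in the class $a$ for which $\delta$
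is represented by a Lagrangian sphere.
\end{prop}

\begin{proof}
Put $\rho=|\xi|$. The resolution of the cone $\sum\xi_i^2=0$ is the total
space of $\cO_{\PP^1}(-2)$, on which $\rho$ is a fiber norm. Fix a small
disc bundle $U=\{\rho<\rho_0\}\subset\tilde X$ which is not affected by the
twist. We modify the form in three steps.

\smallskip
{\it Step 1: making the form K\"ahler near $C$.} Let $m_t$ be fiberwise
multiplication by $t$, and let $e$ be the Euler vector field. Since
$m_0^*\Omega=0$, we have $\Omega=d\nu$ on $U$, where
$$\nu=\int_0^1 t^{-1}\,m_t^*(\iota_e\Omega)\,dt .$$
This form vanishes at the points of $C$, so $|\nu|_\kappa=O(\rho)$. For
large $L$, choose a function $\chi$ of $\rho$ which vanishes for
$\rho\le e^{-2L}$, equals $1$ for $\rho\ge e^{-L}$, and satisfies
$|d\chi|_\kappa=O(1/(L\rho))$. On $U$, replace $\kappa+\Re\Omega$ by
$$\kappa+\Re d(\chi\nu)=\kappa+\chi\Re\Omega+\Re(d\chi\wedge\nu).$$
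The middle term has no effect on taming, and the last term has norm
$O(1/L)$. For large $L$ we obtain a taming form in the same class, equal to
$\kappa$ near $C$.

\smallskip
{\it Step 2: making the form Euclidean near the node.} The form
$dd^c\log\rho^2$ extends across $C$ as the pullback of an area form on
$\PP^1$. For a suitable $c>0$, the form $\kappa-c\,dd^c\log\rho^2$ is exact
on $U$. Since $H^1(U,\cO)=0$, it equals $dd^c\psi$ for a smooth function
$\psi$ on $U$. Hence $\kappa=dd^c\varphi$ on $U\setminus C$, where
$\varphi=c\log\rho^2+\psi$ tends to $-\infty$ along $C$.

Replace $\varphi$ by a regularized maximum \cite[Ch.~I, \S5]{De} of
$\varphi$ and $\rho^2-N$. This function is smooth and strictly
plurisubharmonic on $U\setminus C$. For large $N$ it differs from $\varphi$
only inside the region where the form of Step 1 equals $\kappa$. We obtain
a taming form $\omega_0$ on the smooth part of the twisted surface $X_0$.
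It equals $\kappa+\Re\Omega$ outside $U$, and it equals $dd^c\rho^2$ on
$\{\rho\le r\}$ for some $r>0$.

\smallskip
{\it Step 3: smoothing.} Extend $\eta$ to a continuous family $\eta_s$.
Trivialize the family outside $\{\rho<r/4\}$, by diffeomorphisms $\Psi_s$
from that part of $X_s$ to that part of $X_0$, with $\Psi_0=\mathrm{id}$.
Let $\chi'$ be a cutoff function equal to $1$ for $\rho\le r/2$ and to $0$
for $\rho\ge 3r/4$. Define a closed form $\omega_s$ on $X_s$ by
$$\omega_s=d\bigl(\chi'\,d^c\rho^2+(1-\chi')\,\Psi_s^*d^c\rho^2\bigr)$$
for $\rho\le 7r/8$, and by $\omega_s=\Psi_s^*\omega_0$ elsewhere.

On $\{\rho\le r/2\}$ this is the K\"ahler form $dd^c\rho^2$. On the compact
remainder, $\omega_s$ and the complex structure of $(X_s)_{\eta_s}$
converge to their values at $s=0$. So $\omega_s$ tames $(X_s)_{\eta_s}$ for
small $s$. The sphere $\{\xi\in\R^3\,|\,\rho^2=s\}$ is Lagrangian and
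represents $\delta$. In particular $[\omega_s]\in\delta^\perp$. This class
has the same restriction to $X^\circ$ as $[\kappa+\Re\Omega]$, so it equals
$a$.
\end{proof}

\section{Proof of the main theorems}\label{s:proofs}

A taming form also tames every sufficiently small deformation of the
complex structure. We may therefore assume that the minimal surfaces in the
statements are generic.

\begin{proof}[Proof of Theorem \ref{th:torelli}]
Suppose that $\phi$ satisfies the three conditions. By Proposition
\ref{p:monodromy}, $\phi=\Phi^*$ for the diffeomorphism $\Phi$ of an
irreducible chain. The class $[\omega]$ is admissible all along this chain.
By Proposition \ref{p:chain}, $\Phi^*\omega'$ is isotopic to $\omega$, and
Moser's theorem isotopes $\Phi$ to a symplectomorphism.

Conversely, a symplectomorphism preserves the canonical and symplectic
classes. If $b^+=1$, it therefore preserves the homology orientation. If
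$b^+>1$, compose it with the diffeomorphism of a chain from $X'$ to $X$.
The result is a diffeomorphism of $X$ which fixes $K_X$, and hence the
canonical spin$^c$ structure. The Seiberg--Witten invariant of this
structure is $\pm1$ \cite{Ta}, and it changes sign with the homology
orientation. So the homology orientation is preserved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:spheres}]
A Lagrangian sphere has a neighborhood modeled on $T^*S^2$, which gives
\eqref{eq:nec}. Conversely, let $A$ satisfy \eqref{eq:nec}, so that $A$ is
a root of $f^\perp$. Recenter the family $X_s$ of \S\ref{ss:milnor} at one
of the critical values, which puts us in the situation of \S\ref{s:nodal}.
The resolution $\tilde X$ has a single reducible fiber, with components of
classes $C$ and $F-C$. By Lemma \ref{l:roots}, there is an isometry
$H^2(X,\Z)\to H^2(X_s,\Z)$ which preserves $f$ and the homology
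orientation and maps $A$ to $\delta$. It maps $[\omega]$ to a class
$a\in\delta^\perp$ with $a^2>0$ and $a\cdot F>0$.

Assume first that $p_g>0$. Let $\tilde a\in C^\perp$ correspond to $a$
under \eqref{eq:ident}. For small $\varepsilon>0$, the class
$b=\tilde a-\varepsilon C$ is admissible on $\tilde X$, because
$$b^2=a^2-2\varepsilon^2,\qquad b\cdot C=2\varepsilon,\qquad
b\cdot(F-C)=a\cdot F-2\varepsilon .$$
Apply Proposition \ref{p:twists}$(i)$ to $b$, and then Proposition
\ref{p:vanishing}. We get a taming form in the class $a$ on a twist of
$X_s$, with a Lagrangian sphere in the class $\delta$. Twisting changes
neither the type, nor $f$, nor the homology orientation. So Theorem
\ref{th:torelli} identifies this symplectic manifold with $(X,\omega)$ in
such a way that $\delta$ corresponds to $A$.

Now assume that $p_g=0$. Proposition \ref{p:vanishing}, applied with
$\eta=0$, $\Omega=0$ and any K\"ahler form, gives a taming form $\omega_1$
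on $X_s$ with a Lagrangian sphere $S$ in the class $\delta$. The classes in
$\delta^\perp$ which have positive square and are positive on $F$ form an
open convex cone, which contains $a$ and $[\omega_1]$. We can therefore
write $a=t_0[\omega_1]+\sum t_jA_j$, where all coefficients are positive
and the $A_j$ are integral classes in this cone.

We use \cite[Theorem 1.2]{LW}. It says that, when $b^+=1$, an integral
class with positive square and positive area which is non-negative on all
exceptional spheres has a multiple represented by an embedded symplectic
surface meeting a given Lagrangian sphere minimally. For $A_j$, this
surface is disjoint from $S$. Inflation along it \cite{Mc} adds any
positive multiple of $A_j$ to the symplectic class and does not change the
form near $S$. Starting from $t_0\omega_1$ and treating the $A_j$ in turn,
we reach a form in the class $a$ for which $S$ is Lagrangian.

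Transport this form to $X$ by a chain inducing our isometry, which exists
by \S\ref{s:families}. The result is cohomologous to $\omega$, and
deformation equivalent to it by Proposition \ref{p:chain}. As $b^+=1$, the
two forms are isotopic \cite{Mc,LL}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:periods}]
The period map is well defined and injective by Theorem \ref{th:torelli}.
It is onto by Proposition \ref{p:twists}$(i)$, applied to a generic
surface. If $[\omega]$ is rational, the orthogonal complement of $f$ and
$[\omega]$ in $H$ is an even lattice of signature $(2n-2,10n-2)$, whose
discriminant group is generated by two elements. By
\cite[Corollary 1.13.5]{Ni} it splits off a hyperbolic plane, with a basis
$e,e'$ such that $e^2=e'^2=0$ and $e\cdot e'=1$. For each $c$ in the
complementary summand, $e-(1+\frac12c^2)e'+c$ is a root. Theorem
\ref{th:spheres} applies to all these classes.
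\end{proof}

\begin{proof}[Proof of Theorem \ref{th:blowup}]
After a small deformation, $X$ is the blowup of a generic surface at $k$
points lying in distinct smooth reduced fibers. On the blowup of any
surface with irreducible fibers at such points, a class $a$ is admissible
if and only if
$$a^2>0,\qquad a\cdot F>0,\qquad 0<a\cdot E_i<a\cdot F\quad(1\le i\le k).$$
The ordered configurations of such points on a given surface form a
connected manifold. So an irreducible chain between minimal models lifts
to a chain between the blowups, which matches the exceptional classes in
any prescribed order and preserves admissibility. The sufficiency in $(i)$
now follows from Propositions \ref{p:monodromy} and \ref{p:chain}.

For the necessity, we recall that the class $E$ of any symplectic sphere of
square $-1$ is represented by a holomorphic curve, possibly reducible, and
that two distinct such classes intersect non-negatively \cite{MS}. We have
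$K_X=rf+\sum E_i$ with $r>0$, and $K_X\cdot E=-1$. As $f\cdot E\ge0$, it
follows that $E\cdot E_i<0$ for some $i$, and so $E=E_i$. Thus
symplectomorphisms match the exceptional classes. The other conditions are
obtained as in the minimal case.

We turn to $(ii)$. The Dehn twist along a Lagrangian sphere of class $A$
acts on homology by $c\mapsto c+(c\cdot A)A$, and it permutes the $E_i$.
Either it fixes each of them, and then $A\cdot E_i=0$ for all $i$, or
$A$ has the form $E_i-E_j$. In each case we realize $A$ by choosing a
suitable nodal degeneration.

In the first case, use the degeneration from the proof of Theorem
\ref{th:spheres}, blown up along $k$ sections which lie in distinct smooth
fibers. In the second case, say $A=E_1-E_2$, take coordinates $(z,w)$
centered at a point of a smooth fiber of the minimal model, with $z$ a
coordinate on the base. Blow up the ideal $(w,z^2-s)$ and $k-2$ further
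points in other smooth fibers. In one chart the total space is given by
$s=z^2-wy$, so it is smooth and the central fiber has one node. The
vanishing class is $\pm(E_1-E_2)$. The fiber of $\tilde X$ over $z=0$ has
components $F-E_1$, $\,C=E_1-E_2$ and $E_2$.

In both cases the class $\tilde a\in C^\perp$ determined by $[\omega]$ is
positive on every fiber component other than $C$, since
$0<[\omega]\cdot E_i<[\omega]\cdot F$. Hence $\tilde a-\varepsilon C$ is
admissible for small $\varepsilon>0$. The proof of Theorem
\ref{th:spheres} now applies, with $(i)$ in place of Theorem
\ref{th:torelli}. When $p_g=0$, one adds positivity on the $E_i$ to the
conditions which define the cone.
\end{proof}

\end{document}
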